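\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\DeclareMathOperator{\ob}{ob}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator*{\hocolim}{hocolim}

\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}

\begin{document}

\title[Quotients of a product of elliptic curves]{One-cycles on quotients of a product of elliptic curves}
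\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Letting several elliptic curves degenerate independently, each towards two cusps, gives an obstruction to algebraicity on the abelian varieties isogenous to their product. For one-cycles, this obstruction detects the denominators of the logarithm series. We deduce that every finite abelian group is the defect of the integral Hodge conjecture for one-cycles on some principally polarized abelian variety. We also show that if $C$ is a very general curve whose genus $g$ is large with respect to $N$, and $H\simeq(\Z/N)^g$ is any isotropic subgroup of $JC[N]$, then every curve on $JC/H$ is homologous to an integer multiple of $C$, so that the defect is exactly $\Z/N$. The failure of the conjecture for abelian varieties, at the primes $2$ and $3$, is due to Engel, de Gaay Fortman and Schreieder (2025).
\end{abstract}

\maketitle

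Varieties are complex, and homology is singular homology with integer coefficients. For a smooth projective variety $X$, we write $Z_2(X)$ for the quotient of the group of Hodge classes in $H_2(X)$ by the classes of one-cycles. This is the \emph{defect} of the integral Hodge conjecture for one-cycles. The \emph{minimal class} $\theta^{g-1}/(g-1)!$ of a principally polarized abelian variety $(A,\theta)$ of dimension $g$ is regarded as an element of $H_2(A)=\bigwedge^2H_1(A)$. It is the bivector dual to the Riemann form. A \emph{lattice} is a free abelian group of finite rank, and the shift $[k]$ raises homological degrees by $k$. The main results are in \S3, which ends with a comparison with earlier work.

\section{An obstruction for cycles of any dimension}

Let $S$ be a set with $n\geq1$ elements, let $\T=((\R/\Z)^2)^S$, with coordinates $(x_s,y_s)$, and let $H\subset\T$ be a finite subgroup. Given points $\tau=(\tau_s)_{s\in S}$ of the upper half-plane, the maps $(x_s,y_s)\mapsto x_s\tau_s+y_s$ identify $\T$ with the product of the elliptic curves $E_s=\C/(\Z\tau_s+\Z)$. They identify $\T/H$ with an abelian variety $A_\tau$.

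Let $(x,y)\in(\R/\Z)^2$ act on $Y=\{(u,v)\in\C^2: uv=0\}$ by $(u,v)\mapsto(e^{2\pi ix}u,e^{2\pi iy}v)$. Put $\cY=Y^S/H$, and let $\cY^*\subset\cY$ be the complement of the origin. The equivariant map
$$\varphi_1:(\R/\Z)^2\times\R\to Y,\qquad (x,y,t)\mapsto\big(\max(t,0)e^{2\pi ix},\ \max(-t,0)e^{2\pi iy}\big)$$
induces a map of pairs $\varphi:\T/H\times(\R^S,\R^S\setminus0)\to(\cY,\cY^*)$. Fix an orientation of $\R^S$ and define
$$\ob:H_k(\T/H)\to H_{k+n}(\cY,\cY^*),\qquad \ob(\alpha)=\varphi_*(\alpha\times[\R^S]).$$
This homomorphism does not depend on $\tau$.

\begin{theo}\label{obstruction}
Suppose that the numbers $j(\tau_s)$, $s\in S$, are algebraically independent over $\Q$. If $\alpha\in H_{2d}(A_\tau)$ is the class of an algebraic cycle of dimension $d\geq1$, then $\ob(\alpha)=0$.
\end{theo}

When the $\tau_s$ vary, the cycle spreads out only over a finite cover of the parameter space, whose degree and branch locus are unknown. The next lemma allows one to avoid that branch locus.

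\begin{lem}\label{cube}
Let $\overline M$ be a smooth connected projective curve, $M\subset\overline M$ a dense Zariski open set, and $U_\pm\subset\overline M$ open discs around two points $c_\pm\notin M$, with $U_\pm\setminus c_\pm\subset M$. Call a continuous map $[-1,1]^n\to M^n$ \emph{admissible} if, for each $s$, its $s$-th coordinate sends the face $t_s=\pm1$ into $U_\pm$. Let $\gamma:[-1,1]\to M$ be an admissible path and $B\subset M^n$ a dense Zariski open set. Then $\gamma^n$ is homotopic, through admissible maps, to a map with image in $B$.
\end{lem}

\begin{proof}
We use induction on $n$, the case $n=0$ being trivial. Shrinking $B$, we may assume that $Z=\overline M^n\setminus B$ is a reduced divisor. It is finite and \'etale over a dense Zariski open set $B_1\subset M^{n-1}$. By induction, $\gamma^{n-1}$ is admissibly homotopic to a map $\delta:[-1,1]^{n-1}\to B_1$.

The finite sets $Z_{\delta(t)}\subset\overline M$ form a covering space of the cube. By isotopy extension there is a continuous family of homeomorphisms $h_t$ of $\overline M$ with $h_0=\mathrm{id}$ and $h_t(Z_{\delta(0)})=Z_{\delta(t)}$. The points of $\overline M\setminus M$ are constant sections of the covering, so every $h_t$ fixes them.

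Deform $\gamma$ admissibly into a path $\gamma'$ which avoids $Z_{\delta(0)}$ and whose ends are so close to $c_\pm$ that $h_t(\gamma'(\pm1))\in U_\pm$ for all $t$. This is possible because the cube is compact. The maps
$$(t,t_n)\mapsto\big(\delta(t),\,h_{\lambda t}(\gamma'(t_n))\big),\qquad 0\leq\lambda\leq1,$$
are admissible. For $\lambda=0$ we get $\delta\times\gamma'$, and for $\lambda=1$ the image lies in $B$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{obstruction}]
Choose $N\geq1$ with $NH=0$ and put $\nu=8N$. Let $M$ be the modular curve of $\Gamma(\nu)$ and $\overline M$ its smooth compactification. Let $\cE\to\overline M$ be the universal generalized elliptic curve \cite{DR}. It is defined over $\overline\Q$, its fibres over the cusps are polygons with $\nu$ sides, and the group $(N^{-1}\Z/\Z)^2$ acts on it by translations. Let $c_+$ and $c_-$ be the cusps $i\infty$ and $0$.

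Put $\cX=\cE^S/H$. This is a projective variety over $\overline M^S$, whose restriction $\cA$ to $M^S$ is the family of the $A_\tau$. Let $\cD\subset\cX$ be the locus where at least one coordinate of the base is $c_+$ or $c_-$.

\smallskip
\emph{Step 1: a continuous map $\cX\to\cY$.} We use the Tate uniformization near $c_+$. For a single variable $\tau$, put $w=e^{2\pi i\tau/\nu}$ and $z=e^{2\pi i(x\tau+y)}$, so that $|z|=|w|^{\nu x}$. The sides $C_k$ of the polygon are indexed by $k\in\Z/\nu$. The functions $z/w^k$ and $w^{k+1}/z$ are coordinates on a chart of $\cE$ centred at $C_k\cap C_{k+1}$, and $z/w^k$ restricts to a coordinate on $C_k$. Translation by $(a,b)$ multiplies $z$ by $w^{\nu a}e^{2\pi ib}$.

A fixed decreasing function of $|z/w^k|\in[0,\infty]$ maps $C_k$ onto the arc
$$\{e^{2\pi i\xi}:|\xi-k/\nu|\leq1/(2\nu)\}.$$
This gives a map from the polygon to the unit circle, equivariant for the character $(a,b)\mapsto e^{2\pi ia}$. Extend it to a continuous function $\rho_+:\cE\to\C$ supported over a small disc around $c_+$, and make the extension equivariant by averaging. The same construction at $c_-$, where $y$ plays the role of $x$, gives $\rho_-$. Taking the two discs disjoint, we get an equivariant map $\rho_1=(\rho_+,\rho_-):\cE\to Y$. It induces a map
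$$\rho:\cX\to\cY,\qquad \rho(\cD)\subset\cY^*.$$

Consider the path $\gamma_R:t\mapsto ie^{Rt}$ in $M$, with $t\in[-1,1]$. The coordinates $x,y$ trivialize $\cE$ along it, so $\rho_1$ gives an equivariant map
$$\psi_R:(\R/\Z)^2\times[-1,1]\to Y.$$
If $k\leq\nu x\leq k+1$, then $|z/w^k|\leq1$ and $|w^{k+1}/z|\leq1$. Such points approach $C_k\cup C_{k+1}$ uniformly as $w\to0$. Since $\nu\geq8$, for $R$ large we therefore have $\psi_R(x,y,1)=(u,0)$ with $\mathrm{Re}(ue^{-2\pi ix})>0$. Likewise $\psi_R(x,y,-1)=(0,v)$ with $\mathrm{Re}(ve^{-2\pi iy})>0$.

Two points of $Y$ are joined by a unique shortest path, which depends continuously on them. These paths give an equivariant homotopy from $\psi_R$ to $\varphi_1$, which avoids the origin when $t=\pm1$. Take the product over $S$ and divide by $H$. For $R$ large, we obtain
\begin{equation}\label{compare}
\ob(\alpha)=\rho_*(\alpha\times[\gamma_R^{\,n}])\quad\text{in } H_{2d+n}(\cY,\cY^*).
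\end{equation}

\smallskip
\emph{Step 2: a bound at infinity.} Let $\overline\Sigma$ be a smooth projective variety of dimension $e$, and $\overline\Sigma\to\cX$ a morphism such that the reduced inverse image $\Delta$ of $\cD$ is a simple normal crossings divisor. We claim that
\begin{equation}\label{bound}
H_k(\Delta)\to H_k(\cY^*)\ \text{ is zero for } k\geq e.
\end{equation}

Call \emph{strata} of $\cE$ the surface $\cE$ itself, and the sides and nodes of the polygons over $c_\pm$. To a stratum $p$ attach the subset $W_p\subset Y$ equal to $Y$ if $p=\cE$, and to the arc or point $\rho_1(p)$ otherwise. For a product of strata $p=\prod p_s\neq\cE^S$, put $W_p=\prod W_{p_s}$.

The image of $W_p$ in $\cY^*$ is contractible. Indeed, $H$ rotates each circle by multiples of $2\pi/N$, whereas the arcs have length $2\pi/\nu$. So an element of $H$ which sends a point of $W_p$ into $W_p$ acts trivially on every factor $W_{p_s}\neq Y$. The image of $W_p$ is thus the product of these factors with a finite quotient of a power of $Y$, and that quotient is a cone.

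Now let $Z$ run through the connected components of the intersections of components of $\Delta$. Each $Z$ is irreducible. Lift its image in $\cX$ to an irreducible subvariety of $\cE^S$; the lift is unique up to $H$. Let $p$ be the smallest product of strata containing the lift, and let $W(Z)\subset\cY^*$ be the image of $W_p$. Then $Z$ maps into $W(Z)$, and $Z'\subset Z$ implies $W(Z')\subset W(Z)$. Up to homotopy, the map $\Delta\to\cY^*$ therefore factors as
$$\Delta\simeq\hocolim_Z Z\longrightarrow\hocolim_Z W(Z)\longrightarrow\cY^*.$$
As the $W(Z)$ are contractible, the middle space has the homology of the nerve of the poset of the $Z$. This nerve has dimension at most $e-1$, which proves \eqref{bound}.

\smallskip
\emph{Step 3: spreading out.} By resolution of singularities, we may assume that $\alpha$ is the image of the fundamental class of a smooth connected projective variety of dimension $d$ mapping to $A_\tau$. By hypothesis, the point of $M^S(\C)$ defined by $\tau$ is generic over $\overline\Q$. The situation therefore spreads out. We get a smooth irreducible variety $B_0$ dominating $M^S$, a smooth projective family $\Sigma_0\to B_0$, and a morphism $\Sigma_0\to\cA$ over $M^S$, one fibre of which is the given map.

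The image of $\pi_1(B_0)$ in $\Gamma(\nu)^S$ has finite index, so it is Zariski dense in $\mathrm{SL}_2^S$. It fixes $\alpha$. Hence $\alpha$ is fixed by $\Gamma(\nu)^S$ and defines a global section of the local system $H_{2d}(\cA/M^S)$. Every fibre of $\Sigma_0$ represents the corresponding value of this section.

Choose an irreducible locally closed subvariety $B'\subset B_0$ which is finite and \'etale over a dense Zariski open set $B\subset M^S$. Let $\Sigma$ be the restriction of $\Sigma_0$ to $B'$. Choose a smooth projective compactification $\overline\Sigma$ of $\Sigma$ which maps to $\cX$ and satisfies the hypothesis of Step 2. Its dimension is $n+d$.

\smallskip
\emph{Step 4: conclusion.} Let $\Omega\subset\overline\Sigma$ be a neighbourhood of $\Delta$ which deformation retracts onto $\Delta$ and maps into $\cY^*$. Choose discs $U_\pm$ around $c_\pm$ so small that $\rho_1$ does not vanish above them, and that $\Omega$ contains every point of $\overline\Sigma$ having a base coordinate in $U_+\cup U_-$. Choose $R$ so large that $\gamma_R$ is admissible and \eqref{compare} holds.

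By Lemma \ref{cube}, $\gamma_R^{\,n}$ is admissibly homotopic to a map $\delta:[-1,1]^n\to B$. The family $\cA$ is topologically trivial along the homotopy, and its part above the boundary of the cube maps into $\cY^*$ throughout. Hence $\ob(\alpha)=\rho_*(\alpha\times[\delta])$.

The cube is simply connected, so $\delta$ lifts to $B'$. The pull-back of $\Sigma$ by this lift is a compact oriented manifold with boundary, of dimension $2d+n$. It represents $\alpha\times[\delta]$, and its boundary maps into $\Omega$. The image of $\ob(\alpha)$ under
$$\partial:H_{2d+n}(\cY,\cY^*)\to H_{2d+n-1}(\cY^*)$$
thus comes from $H_{2d+n-1}(\Delta)$. Since $2d+n-1\geq n+d$, it vanishes by \eqref{bound}. Finally, $\partial$ is injective because $\cY$ is contractible.
\end{proof}

\section{Diagrams of lattices and denominators of the logarithm}

Fix an integer $N\geq2$. For a lattice $X$, let $I$ be the augmentation ideal of the group ring $\Z[X]$, and put
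$$P(X)=I/(I^{N+1}+NI).$$
If $(e_i)$ is a basis of $X$ and $t_i=[e_i]-1$, then $P(X)$ is the free $\Z/N$-module on the monomials in the $t_i$ of degree between $1$ and $N$. There are natural maps
\begin{equation}\label{toP}
\Z[X]/N\longrightarrow P(X)\xrightarrow{\ \varepsilon\ }X/N,\qquad [x]\mapsto[x]-1\mapsto x.
\end{equation}

A \emph{diagram} on a finite poset $\Pi$ is a covariant functor on $\Pi$. We write $D(\Pi)$ for the derived category of diagrams of abelian groups. Simplicial abelian groups are regarded as chain complexes, and $P$ is applied to simplicial lattices degree by degree. A weak equivalence of simplicial lattices is a homotopy equivalence, so $P$ preserves it.

For a diagram of lattices $X$, let $K(X,k)$ be the diagram of simplicial lattices which corresponds to $X[k]$ under the Dold--Kan equivalence. Thus $K(X,1)$ is the nerve $BX$. By truncation, any diagram of simplicial lattices whose homology is $X$, placed in degree $k$, is linked to $K(X,k)$ by weak equivalences of such diagrams.

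Let $m\in\Z$. We say that a diagram $L$ of simplicial lattices on $\Pi$ is \emph{$m$-split} if there is a morphism $\sigma:L\to P(L)$ in $D(\Pi)$ such that $\varepsilon\sigma$ is $m$ times the reduction map $L\to L/N$. This property is invariant under weak equivalence. For $L=K(X,k)$, the condition on $\varepsilon\sigma$ may be checked on $H_k$, since $L$ and $L/N$ have no other homology.

\begin{prop}\label{diagram}
There exist a finite poset $\Pi$, a lattice $V\neq0$ and an increasing family $(V_\pi)_{\pi\in\Pi}$ of direct summands of $V$ with the following property. Let $G$ be the diagram $\pi\mapsto V/V_\pi$. If $BG$ is $m$-split, then $N$ divides $m$.
\end{prop}

\begin{proof}
(a) \emph{An example in degree $0$.} Let $\Pi_0=\{a,b_1,b_2,b_3,c\}$, with $b_i<a$ and $b_i<c$. Define a diagram $X_0$ with value $\Z$ at $a$ and at the $b_i$, and value $\Z^2$ at $c$. The maps from the $b_i$ to $a$ are the identity. The three maps to $c$ send $1$ to $(1,0)$, $(0,1)$ and $(1,1)$.

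Suppose that $K(X_0,0)$ is $m$-split. Then $\sigma$ is an ordinary morphism of diagrams $X_0\to P(X_0)$. The elements $\sigma_{b_i}(1)$ all equal $\sigma_a(1)$, which we write as $f(t)=\sum_{k=1}^Nf_kt^k$, with $f_k\in\Z/N$ and $f_1=m$. Since $\sigma_c$ is additive,
$$f(t_1+t_2+t_1t_2)=f(t_1)+f(t_2)\quad\text{in }P(\Z^2).$$
The coefficient of $t_1^kt_2$ gives $(k+1)f_{k+1}+kf_k=0$ for $1\leq k\leq N-1$. Hence $m=\pm Nf_N=0$ in $\Z/N$.

\smallskip
(b) \emph{Raising the degree.} Let $X$ be a diagram of lattices on a finite poset $\Xi$, and let $L=K(X,k)$. Let $CL=L\otimes(\Z[\Delta^1]/\Z[\{0\}])$ be the cone on $L$. It is contractible, and it contains $L$ as a direct summand in each simplicial degree. For $T\subset\{0,\dots,N\}$, let $L_T$ be the sum of copies of $CL$ indexed by $T$, amalgamated along $L$; in particular $L_\emptyset=L$.

Let $\cP$ be the poset of nonempty subsets $T$. For $T\in\cP$, the homology of $L_T$ is the kernel $X'_T$ of the sum map $X^T\to X$, placed in degree $k+1$. This defines a diagram of lattices $X'$ on $\Xi\times\cP$. We claim that if $K(X',k+1)$ is $m$-split, then so is $K(X,k)$.

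For a complex $F$ of diagrams on $\Xi\times\cP$, let $\Tot F$ be the total complex $\bigoplus_{T\in\cP}F_T[1-|T|]$, with the \v Cech differential. This gives a functor $D(\Xi\times\cP)\to D(\Xi)$. Let $\Phi$ be one of the functors $X\mapsto X$, $P(X)$, $X/N$. Then the natural map
\begin{equation}\label{cech}
\Phi(L)\to\Tot\,(\Phi(L_T))_{T\in\cP}
\end{equation}
is a quasi-isomorphism. To see this, fix a point of $\Xi$ and a simplicial degree, and write $L_T=L\oplus\bigoplus_{i\in T}L^{(i)}$. Choose bases of these summands. The augmented \v Cech complex is then a direct sum of complexes indexed by monomials of degree at most $N$. Each monomial misses at least one of the $N+1$ summands $L^{(i)}$, so its complex is acyclic.

If $\sigma$ is an $m$-splitting of $(L_T)_{T\in\cP}$, then \eqref{cech} turns $\Tot(\sigma)$ into an $m$-splitting of $L$. This proves the claim.

Apply this twice to $X_0$. We obtain a diagram of lattices $X$ on $\Xi=\Pi_0\times\cP\times\cP$ such that $K(X,2)$ can be $m$-split only if $N$ divides $m$.

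\smallskip
(c) \emph{Passing to quotients of one lattice.} For this diagram $X$, put
$$V=\bigoplus_{\eta\in\Xi}X_\eta,\qquad Q_\xi=\bigoplus_{\eta\geq\xi}X_\eta\quad(\xi\in\Xi).$$
The projections make $Q$ a diagram of quotients of $V$. The transition maps of $X$ define a morphism $X\to Q$, which is split injective at each point. Let $\Pi=\Xi\times\{0<1\}$, and let $G$ be the diagram $Q\to Q/X$ on $\Pi$. Its values are torsion-free quotients of $V$, so it has the required form.

Put $L_0=BQ$ and $L_1=B(Q/X)$, and let $L'$ be the sum of $L_1$ and $CL_0$ amalgamated along $L_0$. This is a diagram of simplicial lattices on $\Xi$, with homology $X$ placed in degree $2$. For each of the three functors $\Phi$ above we have natural maps
$$\cone\big(\Phi(L_0)\to\Phi(L_1)\big)\longrightarrow\cone\big(\Phi(CL_0)\to\Phi(L')\big)\longleftarrow\Phi(L').$$
The right-hand map is a quasi-isomorphism, because $\Phi(CL_0)$ is acyclic. For the two additive functors, so is the left-hand map. Suppose that $BG$ is $m$-split. Taking cones in the direction $\{0<1\}$ gives a morphism
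$$L'\simeq\cone(L_0\to L_1)\longrightarrow\cone\big(P(L_0)\to P(L_1)\big)\longrightarrow P(L')$$
in $D(\Xi)$. By the naturality of $\varepsilon$, it is an $m$-splitting of $L'$. So $K(X,2)$ is $m$-split, and $N$ divides $m$.
\end{proof}

\section{One-cycles and the integral Hodge conjecture}

In the notation of \S1, let $[E_s]\in H_2(A_\tau)$ be the image of the fundamental class of $E_s$.

\begin{theo}\label{main}
Let $N\geq2$. There exist a set $S$ with $n=n(N)$ elements and a subgroup $H\simeq(\Z/N)^n$ of $\T$ such that the following holds for $A=A_\tau=(\prod E_s)/H$, whenever the $j(\tau_s)$ are algebraically independent over $\Q$.

(a) The product polarization of $\prod E_s$, multiplied by $N$, descends to a principal polarization of $A$, with minimal class $\alpha=\frac1N\sum_s[E_s]$.

(b) The classes of one-cycles on $A$ are exactly the integer combinations of the $[E_s]$.

(c) The group $Z_2(A)$ is cyclic of order $N$, generated by $\alpha$.
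\end{theo}

\begin{proof}
\emph{Step 1: construction.} Take $\Pi$, $V$ and the $V_\pi$ as in Proposition \ref{diagram}. Form a family $(v_s)_{s\in S}$ of primitive vectors of $V$, repetitions being allowed, which consists of a basis of $V$, the sum of the vectors of that basis, and a basis $(v_s)_{s\in S_\pi}$ of $V_\pi$ for each $\pi\in\Pi$.

Let $K$ be the kernel of the surjection $\Z^S\to V$ defined by the $v_s$. Let $K^\perp\subset\Z^S$ be its orthogonal for the standard scalar product. Put
$$\Lambda=\Z^S+\tfrac1NK,\qquad\Lambda'=\Z^S+\tfrac1NK^\perp,\qquad H=\Lambda/\Z^S\times\Lambda'/\Z^S,$$
where the first factor lies in the coordinates $x_s$ and the second in the coordinates $y_s$. Then $H_1(A)=\Lambda\oplus\Lambda'$. Since $K$ is a direct summand of $\Z^S$, we have $H\simeq(\Z/N)^n$, and the pairing
\begin{equation}\label{pairing}
\Lambda\times\Lambda'\to\Z,\qquad(\lambda,\lambda')\mapsto N\sum_s\lambda_s\lambda'_s
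\end{equation}
is perfect. This says that $N$ times the Riemann form of the product is integral and unimodular on $H_1(A)$, which gives (a).

Use \eqref{pairing} to identify the direct summand $\Lambda\otimes\Lambda'$ of $H_2(A)$ with $\mathrm{End}(\Lambda)$. Up to a common sign, which we ignore, $\alpha$ becomes the identity, and $[E_s]$ becomes $N$ times the projector onto the $s$-th coordinate.

\smallskip
\emph{Step 2: the Hodge classes.} The $E_s$ are pairwise non-isogenous, so the $[E_s]$ span the rational Hodge classes in degree $2$. The integral Hodge classes are therefore the rational diagonal matrices $D=(d_s)$ such that $D\Lambda\subset\Lambda$.

Let $D$ be such a matrix. The image of $\Lambda$ in $V\otimes\Q$ is $V$, so $d_sv_s\in V$. As $v_s$ is primitive, $d_s\in\Z$. We also have $DK\subset K+N\Z^S$. Thus $D$ induces an endomorphism of $V/N$ which multiplies $v_s$ by $d_s$. The $v_s$ include a basis and the sum of its vectors, so this endomorphism is a scalar. By primitivity again, all the $d_s$ are congruent modulo $N$.

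The Hodge classes are thus generated by $\alpha$ and the $[E_s]$. Modulo the $[E_s]$, they form a cyclic group of order $N$. To prove (b) and (c), it remains to show that if $m\alpha$ is algebraic, then $N$ divides $m$. By Theorem \ref{obstruction}, we then have $\ob(m\alpha)=0$.

\smallskip
\emph{Step 3: the obstruction as a morphism of diagrams.} For $J\subset S$ put
$$\Lambda^J=\Lambda\cap\Q^J,\qquad\overline\Lambda_J=\Lambda/\Lambda^J=\pr_{S\setminus J}(\Lambda),$$
where $\pr$ denotes a coordinate projection. These form two diagrams of lattices, $\Lambda^\bullet$ and $\overline\Lambda$, on the poset $2^S$ of subsets of $S$. The pairing \eqref{pairing} identifies $\pr_J(\Lambda')$ with the dual lattice $(\Lambda^J)^\vee$.

Cut the cube $[-1,1]^S$ along the coordinate hyperplanes. The cells not contained in its boundary are indexed by the pairs $J\subset J'\subset S$:
$$e_{J,J'}=[-1,0]^J\times\{0\}^{J'\setminus J}\times[0,1]^{S\setminus J'}.$$
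Over the interior of $e_{J,J'}$, the map $\varphi$ collapses $A$ onto the product of two real tori, with fundamental groups $\overline\Lambda_{J'}$ and $(\Lambda^J)^\vee$. For a lattice $X$, the torus $(X\otimes\R)/X$ is functorially homotopy equivalent to $BX$. Filtering by the dimension of the cells and using the Eilenberg--Zilber theorem, we see that $H_*(\cY,\cY^*)$ is the homology of the total complex
$$\bigoplus_{J\subset J'}\Z[B\overline\Lambda_{J'}]\otimes\Z[B((\Lambda^J)^\vee)]\otimes\Z e_{J,J'}.$$
Apply the natural map $\Z[BX]\to BX\to X[1]$ to the second factor. This sends $H_{n+2}(\cY,\cY^*)$ to $H_1$ of the total complex
\begin{equation}\label{rhom}
\bigoplus_{J\subset J'}\Hom\big(\Lambda^J,\Z[B\overline\Lambda_{J'}]\big)\,[-|J'\setminus J|].
\end{equation}
In the direction of $s\in S$, the differential is the difference of two maps: composition with $\overline\Lambda_{J'}\to\overline\Lambda_{J'\cup s}$, and restriction to $\Lambda^{J\setminus s}$.

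The complex \eqref{rhom} computes $R\Hom(\Lambda^\bullet,\Z[B\overline\Lambda])$ in $D(2^S)$. Indeed, the incidence algebra of $2^S$ is the $n$-th tensor power of that of $\{0<1\}$. The latter has a standard bimodule resolution of length one. Since the $\Lambda^J$ are free, the $n$-th tensor power of that resolution yields a projective resolution of $\Lambda^\bullet$, and \eqref{rhom} is the resulting complex of homomorphisms.

Choose a basis $(\lambda_i)$ of $\Lambda$, with dual basis $(\lambda_i')$ of $\Lambda'$. Let $\kappa:\Lambda[1]\to\Z[B\Lambda]$ be the linear map sending each $\lambda_i$ to the $1$-cycle $[\lambda_i]$. The class $\alpha$ is represented by $\sum_i[\lambda_i]\otimes[\lambda_i']$, and the fundamental class of the cube by $\sum_Je_{J,J}$. The image of $\ob(\alpha)$ in $H_1$ of \eqref{rhom} is therefore the composite morphism
$$\Lambda^\bullet[1]\longrightarrow\Lambda[1]\xrightarrow{\ \kappa\ }\Z[B\Lambda]\longrightarrow\Z[B\overline\Lambda],$$
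where $\Lambda$ is regarded as a constant diagram.

This morphism is killed by $m$ in $D(2^S)$. By the exact sequence $0\to\Lambda^\bullet\to\Lambda\to\overline\Lambda\to0$, the map $\Lambda[1]\to\Z[B\overline\Lambda]$ induced by $m\kappa$ factors through a morphism
$$\sigma:\overline\Lambda[1]\to\Z[B\overline\Lambda]$$
of $D(2^S)$. On $H_1$, the map $\kappa$ is the identity and $\Lambda\to\overline\Lambda$ is onto. So $\sigma$ induces multiplication by $m$ on $H_1$.

\smallskip
\emph{Step 4: reduction modulo $N$.} For $\pi\in\Pi$, let $J(\pi)$ be the union of the $S_{\pi'}$ with $\pi'\leq\pi$, and let $I=S\setminus J(\pi)$. The map $\pi\mapsto J(\pi)$ is increasing, so we may restrict $\overline\Lambda$ and $\sigma$ to $\Pi$. The vectors $v_s$, $s\in J(\pi)$, generate $V_\pi$. Hence
$$G_\pi=V/V_\pi=\Z^I/\pr_I(K),\qquad\overline\Lambda_{J(\pi)}=\Z^I+\tfrac1N\pr_I(K).$$
As $G_\pi$ is torsion-free, the projection $\Q^I\to G_\pi\otimes\Q$ induces a morphism of diagrams $q:\overline\Lambda\to G$. The inclusion $\Z^I\subset\overline\Lambda_{J(\pi)}$ sends $\pr_I(K)$ into $N\overline\Lambda_{J(\pi)}$, so it induces a morphism of diagrams $\iota:G\to\overline\Lambda/N$. The composite $q\iota$ is the reduction map $G\to G/N$.

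Now tensor $\sigma$ with $\Z/N$, which is legitimate because its source and target have free terms, and use \eqref{toP}. We obtain a morphism
$$BG\simeq G[1]\xrightarrow{\ \iota\ }(\overline\Lambda/N)[1]\xrightarrow{\ \sigma\ }\Z[B\overline\Lambda]/N\xrightarrow{\ q\ }\Z[BG]/N\longrightarrow P(BG)$$
in $D(\Pi)$. Its composite with $\varepsilon$ induces $m$ times the reduction map on $H_1$. So $BG$ is $m$-split, and Proposition \ref{diagram} shows that $N$ divides $m$.
\end{proof}

\begin{cor}\label{groups}
Every finite abelian group is isomorphic to $Z_2(A)$ for some principally polarized abelian variety $A$ isogenous to a product of elliptic curves.
\end{cor}

\begin{proof}
If $\Hom(A,A')=0$, the summand $H_1(A)\otimes H_1(A')$ of $H_2(A\times A')$ contains no nonzero Hodge class. The projections and inclusions of the factors then give $Z_2(A\times A')\simeq Z_2(A)\oplus Z_2(A')$. Write the group as a sum of cyclic groups, and take a product of varieties as in Theorem \ref{main}, with all the $j$-invariants algebraically independent.
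\end{proof}

Beckmann and de Gaay Fortman \cite{BGF} proved that $Z_2$ vanishes for every product of Jacobians. Let $C$ be a curve of genus $g$, and let $H\simeq(\Z/N)^g$ be a subgroup of $JC[N]$ which is isotropic for the Weil pairing. Then $N$ times the theta polarization descends to a principal polarization of $JC/H$, and the image $[C]$ of the fundamental class of $C$ is $N$ times the minimal class. For $C$ very general, $JC$ has Picard number one, so $Z_2(JC/H)$ is a quotient of $\Z/N$. In large genus this bound is attained.

\begin{theo}\label{jacobian}
Let $N\geq2$ and $g\geq n(N)$. Let $C$ be a very general curve of genus $g$, and let $H\simeq(\Z/N)^g$ be any isotropic subgroup of $JC[N]$. Then the class of every curve on $JC/H$ is an integer multiple of $[C]$, and $Z_2(JC/H)\simeq\Z/N$.
\end{theo}

\begin{proof}
Let $\mathcal J$ be the closure of the locus of Jacobians in the fine moduli space of principally polarized abelian varieties of dimension $g$ with symplectic level $3N$ structure. It is irreducible \cite[\S5]{DM}. It contains the Jacobians of stable curves of compact type, hence all products of $g$ elliptic curves, with any level structure.

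Fix an isotropic subgroup $H\simeq(\Z/N)^g$ of $(\Z/N)^{2g}$. Dividing the universal abelian scheme by $H$ gives a principally polarized abelian scheme over $\mathcal J$. For $0<m<N$, let $\mathcal J_{H,m}\subset\mathcal J$ be the set of points where $m$ times its minimal class is algebraic. By the properness of relative Chow varieties, this is a countable union of closed subvarieties.

We claim that $\mathcal J_{H,m}\neq\mathcal J$. Take the product of the variety $A$ of Theorem \ref{main} with $g-n$ further elliptic curves, each divided by a cyclic subgroup of order $N$. The result is the quotient of a product of $g$ elliptic curves by an isotropic subgroup of its $N$-torsion, isomorphic to $(\Z/N)^g$. Such subgroups form a single orbit under $\mathrm{Sp}_{2g}(\Z/3N)$, so a suitable level structure identifies this one with $H$. The minimal class of the quotient projects to $\alpha\in H_2(A)$, and $m\alpha$ is not algebraic. This proves the claim.

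A very general point of $\mathcal J$ thus lies in none of the sets $\mathcal J_{H,m}$. At such a point the Picard number is one, so the minimal class generates the Hodge classes in $H_2(JC/H)$. The theorem follows.
\end{proof}

Specializing a very general principally polarized abelian variety to one of the varieties $JC/H$, we obtain:

\begin{cor}\label{general}
For $g\geq n(N)$, the class of every curve on a very general principally polarized abelian variety of dimension $g$ is divisible by $N$. \qed
\end{cor}

\begin{rema}
Our starting point is Colliot-Th\'el\`ene's note \cite{CT}, which extends an example of Benoist and Ottem \cite{BO} by means of a construction of Gabber \cite{G}. There a single elliptic curve with transcendental $j$-invariant degenerates to $\mathbb G_m$, and the other factor supplies a Brauer class. An abelian variety has no torsion in its cohomology. In Theorem \ref{obstruction}, the torsion appears instead in the space $\cY$ of simultaneous degenerations.
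\end{rema}

\begin{rema}
The closest earlier work is that of Engel, de Gaay Fortman and Schreieder. They proved that curve classes on a very general principally polarized abelian variety are divisible by $2$ in dimension at least $4$ \cite{EGS1}, and by $3$ in dimension at least $6$ \cite{EGS2}. The idea of testing a curve against a many-parameter degeneration governed by a configuration of vectors is theirs. The proofs above do not use their results. They give the exact defect, of arbitrary order.
\end{rema}

\begin{rema}
The proof of Lemma \ref{cube} uses fibrations in punctured curves, as in Artin's construction of good neighbourhoods \cite{SGA4}. Part (b) of the proof of Proposition \ref{diagram} is Goodwillie's construction \cite[\S1]{Go}, applied to a polynomial functor. That the chain complex of a torus does not split functorially goes back to Charlap and Vasquez \cite{CV}. Related classes underlie Petrov's work on the de Rham complex in characteristic $p$ \cite{P}.
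\end{rema}

\begin{rema}
The construction is explicit but wasteful. Counting ranks in the proof of Proposition \ref{diagram} gives $n(N)\leq2000\,N^2\,16^N$, far from the optimal dimensions obtained in \cite{EGS1,EGS2} for the primes $2$ and $3$. The proof of Theorem \ref{obstruction} needs all the $j$-invariants to vary, so it gives no abelian variety over a number field with $Z_2(A)\neq0$. Nor do we decide the integral Hodge conjecture for cycles of higher dimension on Jacobians or on products of curves.
\end{rema}

\begin{thebibliography}{SGA4}

\bibitem[BGF]{BGF} T. Beckmann and O. de Gaay Fortman, Integral Fourier transforms and the integral Hodge conjecture for one-cycles on abelian varieties, Compos. Math. 159 (2023).

\bibitem[BO]{BO} O. Benoist and J. C. Ottem, Failure of the integral Hodge conjecture for threefolds of Kodaira dimension zero, Comment. Math. Helv. 95 (2020).

\bibitem[CV]{CV} L. S. Charlap and A. T. Vasquez, Characteristic classes for modules over groups I, Trans. Amer. Math. Soc. 137 (1969).

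\bibitem[CT]{CT} J.-L. Colliot-Th\'el\`ene, Cohomologie non ramifi\'ee dans le produit avec une courbe elliptique, Manuscripta Math. 160 (2019).

\bibitem[DM]{DM} P. Deligne and D. Mumford, The irreducibility of the space of curves of given genus, Publ. Math. IH\'ES 36 (1969).

\bibitem[DR]{DR} P. Deligne and M. Rapoport, Les sch\'emas de modules de courbes elliptiques, in \emph{Modular functions of one variable II}, Lecture Notes in Math. 349, Springer, 1973.

\bibitem[EGS1]{EGS1} P. Engel, O. de Gaay Fortman and S. Schreieder, Matroids and the integral Hodge conjecture for abelian varieties, arXiv:2507.15704.

\bibitem[EGS2]{EGS2} P. Engel, O. de Gaay Fortman and S. Schreieder, Optimality of the Prym--Tyurin construction for $\mathcal A_6$, preprint, 2025.

\bibitem[G]{G} O. Gabber, appendix to J.-L. Colliot-Th\'el\`ene, Exposant et indice d'alg\`ebres simples centrales non ramifi\'ees, Enseign. Math. 48 (2002).

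\bibitem[Go]{Go} T. G. Goodwillie, Calculus III: Taylor series, Geom. Topol. 7 (2003).

\bibitem[P]{P} A. Petrov, Non-decomposability of the de Rham complex and non-semisimplicity of the Sen operator, arXiv:2302.11389.

\bibitem[SGA4]{SGA4} M. Artin, Expos\'e XI, in \emph{Th\'eorie des topos et cohomologie \'etale des sch\'emas}, vol. 3, Lecture Notes in Math. 305, Springer, 1973.

\end{thebibliography}

\end{document}
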